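\documentclass[twoside,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\SG}{\mathfrak{S}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\lea}{\lessapprox}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}
\title{Primes in Quadratic Progressions on Short Averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula for primes $n^2+k$, $n\le x$, for almost all $k\le y$ as soon as $y\ge x^{3/5+\varepsilon}$.
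\end{abstract}
\maketitle

\section{Introduction and Statements of Results}

No quadratic polynomial in one variable is known to take infinitely many prime values. For $n^2+k$ with $k\ge1$, Hardy and Littlewood \cite{HL} predicted that
\begin{equation}\label{hl}
\sum_{n\le x}\Lambda(n^2+k)\sim\SG(k)x,\qquad \SG(k)=\prod_{p>2}\left(1-\frac{\leg{-k}{p}}{p-1}\right).
\end{equation}
Let $E(x,k)$ be the difference of the two sides.

Baier and Zhao \cite{BZ1} proved that $E(x,k)$ is small in mean square over the square-free $k\le y$ when $x^2(\log x)^{-A}\le y\le x^2$. In \cite{BZ2} they allowed all $k$ and reached $y\ge x^{1+\varepsilon}$. For $y$ below $x$ the numbers $n^2+k$ form a thin set. Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP} recently entered this range. For almost all $k\le y$ they obtain \eqref{hl} with relative error $O(\nu)$ if $y=x^{1-\nu}$, which is an asymptotic formula when $y=x^{1-o(1)}$. They also obtain a lower bound of the right order if $y\ge x^{4/5}$. Their bilinear estimate is void for $y\le x^{2/3}$, a point which they describe as a hard barrier. We prove the asymptotic formula beyond that point.

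\begin{theorem}\label{thm1}
Given $\varepsilon,B>0$, we have, for $x^{3/5+\varepsilon}\le y\le x^{2-\varepsilon}$,
\[
\sum_{k\le y}|E(x,k)|^2\ll yx^2\left(\frac{\log\log x}{\log x}\right)^2.
\]
Moreover, for all $k\le y$ with at most $O(y(\log x)^{-B})$ exceptions,
\[
\sum_{n\le x}\Lambda(n^2+k)=\SG(k)x\left(1+O\left(\frac{\log\log x}{\log x}\right)\right).
\]
\end{theorem}

In a slightly shorter range we save every power of the logarithm, as in \cite{BZ1}.

\begin{theorem}\label{thm2}
Given $\varepsilon,B>0$, we have, for $x^{2/3+\varepsilon}\le y\le x^{2-\varepsilon}$,
\[
\sum_{k\le y}|E(x,k)|^2\ll\frac{yx^2}{(\log x)^B}.
\]
\end{theorem}

Larger $y$ are the subject of \cite{BZ1,BZ2}. Since $\SG(k)\asymp L(1,\leg{-4k}{\cdot})^{-1}\gg1/\log 2k$, and $\SG(k)$ is bounded in mean square (Lemma~\ref{tail}), Theorem~\ref{thm1} has the following consequence.

\begin{corollary}
Let $y$ be as in Theorem~\ref{thm1}, and let $\cK$ be any set of at least $y(\log x)^{-B}$ integers in $[1,y]$. Then
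\[
\sum_{k\in\cK}\sum_{n\le x}\Lambda(n^2+k)\sim x\sum_{k\in\cK}\SG(k).
\]
\end{corollary}

We apply the circle method to the left side of \eqref{hl}, viewed as a function of $k$. On the minor arcs, Linnik's identity leaves three kinds of sums.

The first are bilinear sums over $ab=n^2+k$ with $x/y<a<y$. The range in \cite{GMPP} is $x/y<a<y^{1/2}$. We begin, as they do, with Cauchy's inequality in $b$. We then observe that the solutions of the resulting pair of equations carry an action of the Heisenberg group, whose centre translates $k$.

The second are bilinear sums with $a$ a little below $x$. Here we keep $k$ and $a$ outside in Cauchy's inequality, as in the factorable Type I estimate of \cite{GMPP}, and finish with the double large sieve.

The third are sums over $ab_1b_2=n^2+k$ with $b_1,b_2$ smooth. We allow $a\le x^{4/5}$, against $x^{1/2}$ in \cite{GMPP}, by passing to Kloosterman sums of half-integral weight as in \cite{DFI}. Bounding an automorphic sum by two norms and averaging these over the level is an idea of Grimmelt and Merikoski \cite{GM1,GM2}. Switching the level with the complementary divisor is due to Deshouillers and Iwaniec \cite{DI}.

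We use the following conventions. \newline

\noindent $e(t)=e^{2\pi it}$, $\LL=\log x$, and $\tau$ is the divisor function.\newline
$\varepsilon<1/10$, $\eta>0$ is small in terms of $\varepsilon$, $P=x^\eta$ and $Q=P^{10}$.\newline
$f\lea g$ means $f\ll x^\epsilon g$ for every $\epsilon>0$. \emph{Negligible} means $O(x^{-A})$ for every $A$.\newline
$\widehat U(t)=\int U(u)e(-ut)\,du$ for functions, and $\widehat w(\xi)=\sum_kw_ke(k\xi)$ for sequences.\newline
A \emph{weight} is a smooth function supported in a fixed compact subset of $(0,\infty)^d$, all of whose derivatives are $\lea1$. By Fourier inversion it is, up to a negligible error, an integral of products of weights in one variable against a measure of mass $\lea1$. We call this \emph{separating variables}.\newline
$\Omega\ge0$ is a fixed weight equal to $1$ on a sufficiently large interval.

\section{Preliminary Lemmas}

Let $\rho_a(k)$ be the number of $\nu\bmod a$ with $a\mid\nu^2+k$. It is well known that
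\begin{equation}\label{rho}
\rho_a(k)\ll\tau(a)s,\quad\text{where $s^2$ is the largest square dividing $(a,k)$.}
\end{equation}

\begin{lemma}\label{div}
Fix $C$. Let $1\le k\le x^2$ and $a,T\le x^{O(1)}$, and let $I\subset[1,x^2]$ be an interval of length at least $x$. Then
\begin{gather*}
\sum_{d\le T}\tau(d)^C\rho_d(k)\ll T\LL^{O(1)},\qquad\sum_{1\le h\le T}\rho_a(h)^2\lea T,\\
\sum_{n\ll x}\tau(n^2+k)^C\ll x\LL^{O(1)},\qquad\sum_{b\in I}\tau(b)^C\ll|I|\LL^{O(1)}.
\end{gather*}
\end{lemma}
\begin{proof}
The first two bounds follow from \eqref{rho}. For the others use the inequality $\tau(m)^C\ll\sum_{d\mid m,\,d\le m^{1/4}}\tau(d)^{O(1)}$ of \cite{Lan}.
\end{proof}

\begin{lemma}[Large Sieve]\label{ls}
If $a_n$ is supported on an interval of length $N$, then
\[
\sum_{q\le T}\ \sideset{}{^*}\sum_{r\bmod q}\Big|\sum_na_ne(rn/q)\Big|^2\ll(T^2+N)\sum_n|a_n|^2,
\]
and the same bound holds for the primitive characters of conductor at most $T$.
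\end{lemma}
\begin{proof}
See Chapter 7 of \cite{IK}.
\end{proof}

\begin{lemma}[Heath-Brown]\label{hb}
For $D,H\le x^{O(1)}$, with $d$ odd and square-free,
\[
\sum_{d\le D}\Big|\sum_{k\le H}w_k\leg{-k}{d}\Big|^2\lea(D\sqrt H+H)\sum_k|w_k|^2 .
\]
\end{lemma}
\begin{proof}
Write $k=2^ik_0s^2$ with $i\in\{0,1\}$ and $k_0$ odd and square-free. For fixed $i$ and $s$, Theorem 1 of \cite{HB} gives the factor $D+H/s^2$. Now apply Cauchy's inequality in $s\le\sqrt H$.
\end{proof}

\begin{lemma}\label{dls}
Let $0<\vartheta\le1$, $1\le J\le x^{1/2}$, $\alpha_m,\beta_n\lea1$, and
\[
\Sigma=\sum_{1\le j\le J}\Big|\sum_{m,n}\alpha_m\beta_ne(\vartheta j\sqrt{mn})\Big|.
\]
\begin{enumerate}
\item[(a)] If $m\asymp M$ and $n\asymp x^2/M$, where $J\ll M\ll x$, then
$\Sigma^2\lea\vartheta^{-2}x^3J(J+x/M)$.
\item[(b)] If $m$ and $n$ each lie in an interval of length $x$ and $m,n\asymp M\ge x$, then
$\Sigma^2\lea\vartheta^{-2}x^3J(J+M/x)$.
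\end{enumerate}
\end{lemma}
\begin{proof}
We may take $j\asymp J$. Let $n\asymp N$, and let $M_1,N_1$ be the lengths of the ranges of $m,n$. The double large sieve \cite[Lemma 2.4]{BI} states that, for bounded coefficients and points $|u|\le X$, $|v|\le Y$,
\[
\Big|\sum_{u,v}a_ub_ve(uv)\Big|^2\ll(1+XY)\,\#\{|u-u'|\le1/Y\}\,\#\{|v-v'|\le1/X\}.
\]
Take for $u$ a translate of $\sqrt n$, and $v=\vartheta j\sqrt m$. Then $X\asymp N_1/\sqrt N$, $Y\asymp J\sqrt M$ and $XY\asymp Jx$. The first count is $\ll N_1(1+J^{-1}\sqrt{N/M})$.

In the second count $|j^2m-j'^2m'|\ll J\Delta/\vartheta$, where $\Delta=\sqrt{MN}/N_1$, and only $O(\vartheta^{-1}J(1+JM_1/M))$ pairs $j,j'$ occur. A pair with $(j,j')=g$ admits
\[
\ll(1+J\Delta/(\vartheta g^2))(1+M_1g^2/J^2)
\]
pairs $m,m'$. So the second count is
\[
\ll\vartheta^{-2}\big(J^2+JM_1+\Delta(J^2+M_1)(1+JM_1/M)\big).
\]
This is $\ll\vartheta^{-2}JM$ in case (a), and $\ll\vartheta^{-2}(Jx+M)$ in case (b).
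\end{proof}

Let $\epsilon_d=1$ or $i$ according as $d\equiv1$ or $3\bmod4$. For $4\mid c$ and $D\equiv0,1\bmod 4$ put
\[
K(m,n;c)=\sideset{}{^*}\sum_{d\bmod c}\epsilon_d\leg cd e\Big(\frac{m\bar d+nd}{c}\Big),\qquad
T_h(D;l)=\sum_{\substack{b\bmod 2l\\ b^2\equiv D\bmod 4l}}e\Big(\frac{hb}{2l}\Big).
\]

\begin{lemma}[Kohnen]\label{koh}
With $K^+(m,n;l)=\frac{1-i}{4\sqrt l}(2-1_{2\mid l})K(m,n;4l)$, we have
\[
T_h(D;l)=\sum_{d\mid(h,l)}K^+\Big(\frac{h^2}{d^2},D;\frac ld\Big),\qquad
K^+(h^2,D;l)=\sum_{d\mid(h,l)}\mu(d)T_{h/d}\Big(D;\frac ld\Big).
\]
\end{lemma}
\begin{proof}
The first identity is from \cite{Koh}. It is stated in this form in Section 2 of \cite{AD}, where one takes the trivial genus character. The second follows by M\"obius inversion.
\end{proof}

\section{The Major Arcs}

From now on $x^{3/5+\varepsilon}\le H\le x^{2-\varepsilon}$. Let $V$ be a fixed weight with $0\le V\le1$. Let $W$ be smooth and supported in $[1/2,2]$, with $W^{(j)}\ll\LL^{O(j)}$. Put
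\[
\psi_f(k)=\sum_nW(n/x)f(n^2+k).
\]

We first remove a small part of $\Lambda$. Let $z=x^{1/5}$, and let $\varrho$ be the indicator function of the integers $d>1$ without prime factors $\le z$. For $m\ll x^2$, Linnik's identity (see Chapter 13 of \cite{IK}) reads
\begin{equation}\label{linnik}
\Lambda(m)\varrho(m)=\log m\sum_{j\le10}\frac{(-1)^{j-1}}{j}\sum_{d_1\cdots d_j=m}\varrho(d_1)\cdots\varrho(d_j).
\end{equation}
Insert a smooth dyadic partition of unity $u(d_i/D_i)\ge0$ in each variable. Let $R$ be a power of $\LL$, with exponent large in terms of $B$. If $H<x^{2/3+\varepsilon}$, call a box $(D_1,\dots,D_j)$ \emph{bad} when two of the $D_i$ lie in $[x^{1/4},x^{0.41}]$ and have ratio between $1$ and $R^9$. If $H\ge x^{2/3+\varepsilon}$, no box is bad. Let $\Lambda_1$ be the contribution of the bad boxes to \eqref{linnik}, and put
\[
\Lambda_0=\Lambda-\Lambda_1,\qquad \sigma(\xi)=\sum_m\Lambda_0(m)e(\xi m)\frac{W(\sqrt m/x)}{2\sqrt m}.
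\]
Note that $\Lambda_0,\Lambda_1\ll\LL$. Our main task is to prove that
\begin{equation}\label{goal}
\sum_kV(k/H)^2\,|\psi_{\Lambda_0}(k)-\sigma(0)\SG(k)|^2\ll Hx^2\LL^{-B}.
\end{equation}

Put $g(r,q)=q^{-1}\sum_{\nu\bmod q}e(-r\nu^2/q)$, so that $|g(r,q)|^2\le2/q$ for $(r,q)=1$. As computed in Section 4 of \cite{BZ1},
\begin{equation}\label{SQ}
\SG_Q(k):=\sum_{q\le Q}\frac{\mu(q)}{\varphi(q)}\sideset{}{^*}\sum_{r\bmod q}g(r,q)e\Big(-\frac{rk}q\Big)=\sum_{\substack{q\le Q\\2\nmid q}}\frac{\mu(q)}{\varphi(q)}\leg{-k}q,
\end{equation}
and the last series, when completed, sums to $\SG(k)$. Let $\MM(\Delta)$ be the set of $\xi\in\R/\Z$ within $\Delta/H$ of a fraction $r/q$ with $q\le Q$. The major arcs are $\MM=\MM(2Q)$, and $\mm$ is their complement. Put
\[
F(k)=V(k/H)\big(\psi_{\Lambda_0}(k)-\sigma(0)\SG_Q(k)\big).
\]

\begin{proposition}\label{major}
We have $\int_\MM|\widehat F(\xi)|^2d\xi\ll Hx^2\LL^{-B}$.
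\end{proposition}
\begin{proof}
Let $\xi=r/q+\beta\in\MM$ and $V_\beta(t)=V(t)e(\beta Ht)$. The transform of $V(k/H)\psi_{\Lambda_0}(k)$ at $\xi$ is
\[
\sum_m\Lambda_0(m)e\Big(\frac{rm}q\Big)\sum_ne\Big(-\frac{rn^2}q\Big)W\Big(\frac nx\Big)V_\beta\Big(\frac{m-n^2}H\Big).
\]
Here $\sqrt m-n\ll H/x$. With an error $\lea QHx^{1-\varepsilon}$ we may therefore replace $W(n/x)$ by $W(\sqrt m/x)$, and $m-n^2$ by $2\sqrt m(\sqrt m-n)$. By Poisson summation the sum over $n$ becomes
\[
\frac{HW(\sqrt m/x)}{2q\sqrt m}\sum_j\sum_{\nu\bmod q}e\Big(\frac{j\nu-r\nu^2-j\sqrt m}q\Big)\widehat V\Big(-\beta H-\frac{jH}{2q\sqrt m}\Big).
\]
The term $j=0$ contributes $H\widehat V(-\beta H)g(r,q)\sigma(r/q)$. The terms with $|j|>x^{2/5}$ are negligible.

For the other terms, apply Vaughan's identity to $\Lambda$ with both parameters equal to $x^{1/2}$. This gives linear sums with a coefficient supported on $d\le x^{1/2}$, and bilinear sums with a factor of size $x^{1/2}\ll M\ll x$. The function $\Lambda_1$ is already a sum of $\LL^{O(1)}$ bilinear sums of this kind. We remove the smooth factors, and in the bilinear sums also $e(rm/q)$, at a cost $Q^{O(1)}$. After summation over $j$, the second derivative test bounds the linear sums by $Q^{O(1)}x^{17/10}$, and Lemma~\ref{dls}(a) bounds the bilinear sums by $Q^{O(1)}x^{2-1/20}$. Using \eqref{SQ}, we obtain
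\[
\widehat F(\xi)=H\widehat V(-\beta H)g(r,q)\Big(\sigma\Big(\frac rq\Big)-\frac{\mu(q)}{\varphi(q)}\sigma(0)\Big)+O\big(Q^{O(1)}Hx(x^{-1/20}+x^{-\varepsilon})\big).
\]
Since $\MM$ has measure $O(Q^3/H)$, the error is acceptable. It remains to show that
\[
\sum_{q\le Q}\frac1q\sideset{}{^*}\sum_{r\bmod q}\Big|\sigma\Big(\frac rq\Big)-\frac{\mu(q)}{\varphi(q)}\sigma(0)\Big|^2\ll x^2\LL^{-B}.
\]
For $q>\LL^{B+2}$ this follows from Lemma~\ref{ls}. For smaller $q$ it follows from the Siegel--Walfisz theorem, which in the case of $\Lambda_1$ is applied to the largest prime factor of $d_1$.
\end{proof}

\section{The Singular Series}

\begin{lemma}\label{tail}
Let $c_q=\mu(q)/\varphi(q)$ for all odd $q$, or let $c_q=1/q$ for odd primes $q$, with $c_q=0$ otherwise. For $Q^2\le y\le x^2$ we have
\[
\sum_{k\le y}\Big|\sum_{q>Q}c_q\leg{-k}q\Big|^2\lea\frac yQ,\qquad\sum_{k\le y}\SG(k)^2\ll y .
\]
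\end{lemma}
\begin{proof}
We follow Section 5 of \cite{BZ1}. Fix $\epsilon>0$. The character $\leg{-4k}{\cdot}$ is non-principal, so the terms with $q>\exp(x^\epsilon)$ are negligible by the Siegel--Walfisz theorem, for primes or for the M\"obius function. There remain $O(x^\epsilon)$ dyadic ranges $q\asymp D$, and in each of them $\sum|c_q|^2\ll1/D$.

If $D\le y^2$, the dual of Lemma~\ref{hb} bounds the mean square by $\lea\sqrt y+y/D$. If $D>y^2$, write $k=k_0s^2$ with $k_0$ square-free. Different $k_0$ give different primitive characters, of conductor at most $4y$. Hence Lemma~\ref{ls} gives $O(1)$ for each $s\le\sqrt y$. This proves the first bound.

The second follows from the first, since $\sum_{k\le y}\SG_Q(k)^2\ll y$ by \eqref{SQ} and the dual of Lemma~\ref{ls}.
\end{proof}

\section{The Minor Arcs}

Call a sequence $w_k$ \emph{minor} if it is supported on $k\asymp H$, if $\sum|w_k|^2\le H$, and if $\widehat w$ is negligible on $\MM(Q)$. The sum of a minor sequence against a bounded function of period at most $Q$ is negligible. Put
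\[
\cS(f)=\sum_kw_k\psi_f(k).
\]

Let $F_\mm$ be the sequence with transform $1_\mm\widehat F$. If $F_\mm\ne0$, then
\[
w_k=\sqrt H\,V(k/H)\overline{F_\mm(k)}/\|F_\mm\|
\]
is minor, because the transform of $V(k/H)$ is negligible at distance $Q/H$ or more from the integers. By Parseval's identity,
\[
\sqrt H\|F_\mm\|=\cS(\Lambda_0)-\sigma(0)\sum_kw_k\SG_Q(k),
\]
and the last sum is negligible. In view of Proposition~\ref{major} and Lemma~\ref{tail}, \eqref{goal} will follow from
\begin{equation}\label{minor}
\cS(\Lambda_0)\ll Hx\LL^{-B}\quad\text{for every minor $w$.}
\end{equation}
We fix such a $w$. The next lemma disposes of all main terms.

\begin{lemma}\label{mt}
Let $h$ be a function of period $q\le P$ with $|h|\le1$, and put
\[
\rho_{a,h}(k)=\frac1q\sum_{\substack{\nu\bmod aq\\a\mid\nu^2+k}}h\Big(\frac{\nu^2+k}a\Big).
\]
For $A\le x^2$ we have $\sum_{a\asymp A}\big|\sum_kw_k\rho_{a,h}(k)\big|\lea AH/P$.
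\end{lemma}
\begin{proof}
Write $a=a_1a_2$, where $a_2$ is the product of the primes $p\nmid2q$ that divide $a$ exactly once. There are $\lea T^{1/2}$ possible $a_1\le T$, so $\lea A/P$ values of $a$ have $a_1>P^2$. Each contributes $\lea H$ by Lemma~\ref{div}.

Let $a_1\le P^2$. By the Chinese remainder theorem,
\[
\rho_{a,h}(k)=\varpi(k)\sum_{d\mid a_2}\leg{-k}d,
\]
where $\varpi$ has period $a_1q\le P^3$, and $\varpi\lea P$ by \eqref{rho}. Split $k$ into classes modulo $a_1q$. The terms with $d\le P^7$ are negligible. Each $d$ divides $O(A/(a_1d))$ values of $a_2$. By Lemma~\ref{hb} and Cauchy's inequality, the terms with $d\asymp D\gg P^7$ thus contribute
\[
\lea AP\cdot P^{3/2}(\sqrt H+H/D)^{1/2}H^{1/2}\ll AH/P.\qedhere
\]
\end{proof}

\begin{proposition}\label{short}
Let $\alpha_a,\beta_b\lea1$, with $\alpha$ supported on $a\asymp A$, where
\[
P^6x/H\le A\le P^{-6}\min(H,x).
\]
Then $\cS(\alpha*\beta)\lea HxP^{-1/16}$.
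\end{proposition}
\begin{proof}
Put $S=P^{1/8}$. By Lemma~\ref{div} each $a$ contributes $\lea Hx/A$. We may therefore discard the $O(A/S)$ values of $a$ divisible by a square larger than $S^2$. For the others $\rho_a(k)\lea S$. Cauchy's inequality in $b$ gives
\begin{equation}\label{cb}
|\cS(\alpha*\beta)|^2\lea\frac{x^2}A\sum_{a,a'}|\langle f,f'\rangle|.
\end{equation}
Here $f$ and $f'$ are the functions of $(b,n,n')\in\Z^3$ given by
\begin{gather*}
k=ab-n^2,\quad k'=a'b-n'^2,\quad f=w_kW(n/x)\omega,\quad f'=w_{k'}W(n'/x)\omega,\\
\omega=\Omega(n/x)\Omega(n'/x)\Omega(k/H)\Omega(k'/H).
\end{gather*}
With $\theta=\sqrt{a'/a}$ we have
\begin{equation}\label{kk}
k'=\theta^2k+(\theta n-n')(\theta n+n').
\end{equation}
So $\theta n-n'\ll H/x$ on the support of $\omega$.

Give $\R^2$ the norm
\[
\|(\ell,m)\|=\max\big(|\ell|A/x,\ |m-\ell\sqrt{aa'}|\,x/H\big).
\]
Its unit ball has area $4H/A$. So $\Z^2$ has a basis $(\ell_1,m_1),(\ell_2,m_2)$, of determinant $1$, whose norms are the successive minima $\lambda_1\le\lambda_2$, and $\lambda_1\lambda_2\asymp A/H$. The number of lattice points of norm $O(1)$ is $O(N)$, where $N=(1+\lambda_1^{-1})(1+\lambda_2^{-1})$.

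Fix $k\ll H$ and the class of $n$ modulo $a$. Any two points with $n,n'\asymp x$ and $k'\ll H$ then differ in $(n,n')$ by $(a\ell,m)$, where $\|(\ell,m)\|\ll1$. Hence
\begin{equation}\label{fibre}
\text{each $k\ll H$ arises from $\lea SN$ points with $n,n'\asymp x$, $k'\ll H$,}
\end{equation}
and the same holds with $k$ and $k'$ interchanged. In particular $\|f\|^2,\|f'\|^2\lea SNH$.

\emph{Pairs with $\lambda_2>P^{-2}$.} These have $\lambda_1\ll P^2A/H$ and $N\ll P^2/\lambda_1$. Suppose that a non-zero $(\ell,m)$ has norm at most $\lambda\ll P^2A/H$. Then $|m-\ell\sqrt{aa'}|<1$, so we may take $1\le\ell\le\lambda x/A\le A$. Also $m\ll\ell A$, and
\[
d=\ell^2aa'-m^2\ll D:=\ell A\lambda H/x.
\]
Given $\ell$ and $d$, there are $O(\rho_{\ell^2}(d)A/\ell)$ choices of $m$, and $\sum_{d\ll D}\rho_{\ell^2}(d)\lea\ell+D$. So $\lea\lambda x+\lambda^2AH$ pairs $a,a'$ have $\lambda_1\le\lambda$. Summing dyadically over $\lambda\ge A/x$, we find that the present pairs satisfy
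\[
\sum N\lea P^2x+P^4A^2\ll AH/P^2.
\]
They contribute $\lea SH^2x^2/P^2$ to \eqref{cb}.

\emph{Pairs with $\lambda_2\le P^{-2}$.} Now $N\ll H/A$. Put $Y^2=SH^2/A$, so that $\|f\|,\|f'\|\lea Y$. Choose powers of two $R_i\asymp1/(P\lambda_i)$. Then $R_i\gg P$ and $R_1R_2\asymp H/(AP^2)$. Define bijections of $\Z^3$ by
\begin{align*}
U(b,n,n')&=(b+2n\ell_1+a\ell_1^2,\ n+a\ell_1,\ n'+m_1),\\
U'(b,n,n')&=(b+2n'\ell_2+a'\ell_2^2,\ n+m_2,\ n'+a'\ell_2),\\
Z(b,n,n')&=(b+2,n,n').
\end{align*}
Then $U$ fixes $k$, $U'$ fixes $k'$, and $Z$ commutes with both. Since $\ell_1m_2-\ell_2m_1=1$, we have $UU'=ZU'U$, and so
\begin{equation}\label{comm}
U^iU'^j=Z^{ij}U'^jU^i .
\end{equation}

Let $0\le i\le R_1$ and $0\le j\le R_2$. The map $U^i$ moves $n,n'$ by $O(x/P)$ and $\theta n-n'$ by $O(H/(xP))$. By \eqref{kk} it moves $k'$ by $O(H/P)$ near the support of $\omega$. The same holds for $U'^j$ with the roles reversed. Hence \eqref{fibre} gives
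\[
\|f\circ U^i-f\|,\ \|f'\circ U'^j-f'\|\lea Y/P .
\]
Let $\mathbb E_i,\mathbb E_j$ denote averages over $1\le i\le R_1$ and $1\le j\le R_2$. It follows that
\begin{gather*}
|\langle f,f'\rangle|\lea Y\|\mathbb E_jf\circ U'^j\|+Y^2/P,\\
\|\mathbb E_jf\circ U'^j\|^2\lea\mathbb E_j|\langle f\circ U'^j,f\rangle|+Y^2/P .
\end{gather*}
By \eqref{comm},
\[
\langle f\circ U'^j,f\rangle=\langle f\circ U^iZ^{-ij}U'^j,f\circ U^i\rangle ,
\]
and this differs from $\langle f\circ Z^{-ij}U'^j,f\rangle$ by $\lea Y^2/P$. We average over $i$. The map $Z^{-ij}$ fixes $n,n'$ and moves $k,k'$ by $O(H/P^2)$. Using \eqref{fibre} again, we obtain
\[
|\langle f\circ U'^j,f\rangle|\lea Y^2\big(P^{-1}+H^{-1/2}\|w^{(aj)}\|\big),\qquad w^{(d)}_k=\mathbb E_i\,w_{k-2di}.
\]

There are $O(\LL^2)$ possible $(R_1,R_2)$; fix one. With $D\asymp AR_2$, Parseval's identity gives
\[
\frac1A\sum_{a\asymp A}\mathbb E_j\|w^{(aj)}\|^2\lea\int_0^1|\widehat w(\xi)|^2\frac1{DR_1}\sum_{d\le D}\min\Big(R_1,\frac1{\|d\xi\|}\Big)d\xi .
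\]
We may assume that $\xi\notin\MM(Q)$. Dirichlet's theorem then provides $|\xi-r/q|\le q^{-2}$ with $(r,q)=1$ and $Q<q\le H/Q$. The standard bound for the sum over $d$ shows that the factor multiplying $|\widehat w(\xi)|^2$ is
\[
\ll\LL\Big(\frac1q+\frac1{R_1}+\frac1D+\frac q{DR_1}\Big)\lea\frac1P .
\]
By H\"older's inequality the present pairs satisfy $\sum|\langle f,f'\rangle|\lea A^2Y^2P^{-1/4}$. They contribute $\lea H^2x^2P^{-1/8}$ to \eqref{cb}.
\end{proof}

\section{Bilinear Sums with Nearly Equal Factors}

\begin{proposition}\label{long}
Let $H\le x$ and $x^{9/10}\ll A\ll x/R^2$. Let $\alpha,\beta\ll\tau^{O(1)}$, with $\alpha$ supported on $a\asymp A$. Then
\[
\cS(\alpha*\beta)\ll Hx\LL^{O(1)}R^{-1/40},
\]
where the exponent of $\LL$ does not depend on $R$.
\end{proposition}
\begin{proof}
We may assume that $\beta$ is supported on $b\asymp M=x^2/A$. Replace $W(n/x)$ by $W(\sqrt{ab}/x)$ and remove it by Mellin inversion. It then suffices to bound
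\[
\sum_{a,k}\alpha_aw_k\sum_{\substack{n\ge1\\a\mid n^2+k}}\beta\Big(\frac{n^2+k}a\Big).
\]
Put $D=R^{1/20}$, and cover the support of $\beta$ by disjoint intervals $I$ of length $Y=xR^{1/2}$. On each $I$ write $\beta=\beta^\sharp+\beta^\flat$, where $\beta^\sharp$ is the orthogonal projection of $\beta$ on the span of the functions $e(rb/q)$ with $q\le D$. The Gram matrix of these functions is $Y(\mathrm{Id}+o(1))$. By Lemma~\ref{div}, their coefficients in $\beta^\sharp$ are therefore $O(\LL^{O(1)})$.

\emph{The part $\beta^\sharp$.} Let $I=(t,t+Y]$ and $h(b)=e(rb/q)$. Splitting $n$ into classes modulo $aq$, and using $k\ll x$, we get
\[
\sum_{\substack{n\ge1,\ a\mid n^2+k\\(n^2+k)/a\in I}}h\Big(\frac{n^2+k}a\Big)=\frac{\sqrt{t+Y}-\sqrt t}{\sqrt a}\rho_{a,h}(k)+O(q\rho_a(k)).
\]
The main terms contribute $\lea Hx/P$ by Lemma~\ref{mt}. The errors contribute $\ll Hx\LL^{O(1)}D^3R^{-1/2}$ by Lemma~\ref{div}.

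\emph{The part $\beta^\flat$.} Replace $n$ by $n+a\ell$, average over even $\ell\le2R$, and apply Cauchy's inequality in $a,k,n$. By Lemma~\ref{div}, the square of this part is
\begin{equation}\label{vdc}
\ll Hx\LL^{O(1)}\frac1R\sum_{\substack{0\le\ell\le2R\\2\mid\ell}}|C(\ell)|,\qquad
C(\ell)=\sum_{\substack{a,k,n\ge1\\a\mid n^2+k}}\Omega\Big(\frac aA\Big)\Omega\Big(\frac kH\Big)\beta^\flat_{b_1}\overline{\beta^\flat_{b_2}},
\end{equation}
where $b_1=(n^2+k)/a$ and $b_2=b_1+2n\ell+a\ell^2$. The same lemma gives $C(\ell)\ll D^4Hx\LL^{O(1)}$, which suffices for $\ell\le R^{3/4}$.

Let $\ell>R^{3/4}$. As $\ell$ is even, we may sum instead over $a$ and over $b_1<b_2$ with $b_1\equiv b_2\bmod2\ell$. Put $s=\sqrt{b_1b_2}$ and $a_0=(\sqrt{b_2}-\sqrt{b_1})^2/\ell^2$. Then
\[
k=(a-a_0)\big(s-(a-a_0)\ell^2/4\big),\qquad a-a_0\ll H/M .
\]
With an error $\lea H$ we may replace $\Omega(a/A)\Omega(k/H)$ by $\Omega(a_0/A)\Omega((a-a_0)s/H)$. The condition $n\ge1$ is then automatic. Poisson summation in $a$ leaves
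\begin{equation}\label{pa}
H\sum_{\substack{b_1<b_2\\b_1\equiv b_2\bmod2\ell}}\beta^\flat_{b_1}\overline{\beta^\flat_{b_2}}\,\frac{\Omega(a_0/A)}s\sum_j\widehat\Omega\Big(\frac{jH}s\Big)e\Big(\frac{2js-j(b_1+b_2)}{\ell^2}\Big).
\end{equation}
Here $b_2-b_1\asymp\ell x$, and only $|j|\lea M/H\ll x^{1/2-\varepsilon}$ matter.

For $j\ne0$, split $b_1,b_2$ into classes modulo $\ell^2$ and into $\lea M/x$ pairs of intervals of length $x$. Separate variables and apply Lemma~\ref{dls}(b). These terms contribute $\lea(H/M)(M/x)x^{2-\varepsilon}=Hx^{1-\varepsilon}$.

For $j=0$, note that $\Omega(a_0/A)/s$ has partial derivatives $O(1/(M\ell x))$. We replace it by a constant on each product $I\times I'$, with an error $\ll Hx\LL^{O(1)}R^{-1/4}$. Each $I$ is paired with $O(\ell x/Y)$ intervals $I'$. What remains is therefore
\[
\ll\frac{H\ell x}{MY}\sum_I\sum_{\nu\bmod2\ell}\Big|\sum_{\substack{b\in I\\b\equiv\nu}}\beta^\flat_b\Big|^2
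=\frac{Hx}{2MY}\sum_I\sum_{r\bmod2\ell}\Big|\sum_{b\in I}\beta^\flat_be\Big(\frac{rb}{2\ell}\Big)\Big|^2 .
\]
Fractions with reduced denominator $q\le D$ contribute nothing. On average over $\ell$, each other fraction has multiplicity $O(1/q)$. So Lemma~\ref{ls} bounds the average by $Hx\LL^{O(1)}/D$.

Altogether \eqref{vdc} is $\ll H^2x^2\LL^{O(1)}(D^4R^{-1/4}+D^{-1})$, as required.
\end{proof}

\section{Sums with Two Smooth Variables}

\begin{proposition}\label{two}
Let $\alpha_a\lea1$ be supported on $a\asymp A\ll x^{4/5}$, let $V_1,V_2$ be weights, and let $AB_1B_2\asymp x^2$. Then
\[
\cS\big(\alpha*V_1(\cdot/B_1)*V_2(\cdot/B_2)\big)\lea HxP^{-1/4}.
\]
\end{proposition}

We prepare the proof with three lemmas on Poincar\'e series. Let $G$ be the metaplectic group. Its elements are pairs $(g,\iota)$, where $g\in SL_2(\R)$ has bottom row $v=(v_1,v_2)$ and $\iota(\zeta)$ is a holomorphic square root of $v_1\zeta+v_2$ on the upper half-plane. Let $\Gamma$ be the preimage of $\Gamma_0(4q)$, and let $\chi$ be the character of $\Gamma$ given by the theta multiplier. For the principal branch and bottom row $(c,d)$ it equals $\leg cd\epsilon_d^{-1}$. Let $\mathcal H_q$ be the space of functions on $G$ that transform on the left by $\chi$ and are square-integrable on $\Gamma\backslash G$. Let $R_t$ be right translation by $\mathrm{diag}(1/t,t)$.

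\begin{lemma}\label{gap}
Let $\xi,\xi'\in\mathcal H_q$ be eigenvectors of the rotation group, orthogonal to the subrepresentation generated by the holomorphic forms of weight $1/2$. For $t\ge1$ we have, with an absolute implied constant,
\[
\langle R_t\xi,\xi'\rangle\ll t^{-3/4}\log(2t)\,\|\xi\|\|\xi'\| .
\]
\end{lemma}
\begin{proof}
Every Laplace eigenvalue of weight $1/2$ on $\Gamma_0(4q)$ is either $3/16$, which belongs to the holomorphic forms, or at least $15/64$ \cite{Sar}. So the orthogonal complement in question consists of a tempered part and finitely many complementary series with eigenvalue $1/4-\nu^2$, $\nu\le1/8$. The rotation-finite matrix coefficients of the latter are $O(t^{-3/4})$.

Tensor with the spherical complementary series of $SL_2(\R)$ whose spherical function is $\asymp t^{-1/4}$. By Theorem 1 of \cite{CHH}, a representation with a dense set of vectors whose coefficients lie in $L^{2+\epsilon}$ for all $\epsilon>0$ is tempered. So the tensor product is tempered. By Theorem 2 there, which holds for groups with finite centre (see \cite{He}), its coefficients on unit eigenvectors of the rotation group are at most $\Xi\ll t^{-1}\log2t$. Divide by $t^{-1/4}$.
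\end{proof}

On the set where $v_1>0$ and $\iota$ is principal, use the coordinates $u=g\infty$ and $v$. Haar measure is $du\,dv$. Given a rapidly decaying sequence $\ba=(a_m)$ and $\Psi\in C_c^\infty((0,\infty)^2)$, let $f=\Psi(v)\sum_ma_me(mu)$ on this set, and $f=0$ elsewhere. With $\Gamma_\infty$ the group of integer translations, put
\[
\cP_q(\ba,\Psi)(g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\bar\chi(\gamma)f(\gamma g).
\]

Suppose that $g$ and $\gamma g$ both lie in the coordinate set. Then $\gamma$ has the principal branch. If its bottom row is $(c,d)$ with $c\ne0$, and $r=cu+d$, then $r>0$ and $\gamma g$ has coordinates
\[
u'\equiv\frac{\bar d}c-\frac1{cr}\bmod1,\qquad v'=\Big(rv_1,\ rv_2-\frac c{v_1}\Big).
\]
Unfolding therefore gives
\begin{multline}\label{unf}
\langle\cP_q(\ba,\Psi'),\cP_q(\bb,\Psi)\rangle=\langle\Psi',\Psi\rangle\sum_ma_m\bar b_m\\
+\sum_{\substack{c\ne0\\4q\mid c}}\sum_{m,n}a_m\bar b_n\frac{K(m,n;c)}{|c|}\iint\Psi'(v')\overline{\Psi(v)}\,e\Big(-\frac m{cr}-\frac{nr}c\Big)dr\,dv .
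\end{multline}
When the two series coincide, the terms with $c<0$ are conjugate to those with $c>0$, as one sees on replacing $\gamma$ by $\gamma^{-1}$.

For a weight $V_0$ and $C>0$ put
\[
\cK_q(\ba,\bb)=\sum_{4q\mid c}\frac{V_0(c/C)}c\sum_{m,n}a_m\bar b_nK(m,n;c).
\]
Write $\Psi_C(v)=\Psi(v/C)$. All parameters below are $x^{O(1)}$.

\begin{lemma}\label{sep}
Let $C=tC_1C_2$ with $t\ge1$. Suppose that, for some $\epsilon>0$, the tails of $\ba$ and $\bb$ outside $|m|\le C_1^2x^{-\epsilon}$ and $|n|\le C_2^2x^{-\epsilon}$ are negligible. Then, up to a negligible error,
\[
\cK_q(\ba,\bb)=\frac t{C_1C_2}\int\big\langle R_t\cP_q(\ba',\Psi'_{C_1}),\cP_q(\bb',\Psi_{C_2})\big\rangle\,d\mu .
\]
Here $\mu$ is a measure of mass $\lea1$, independent of $q$, on weights $\Psi,\Psi'$ and sequences $a'_m=(m/C_1^2)^ia_m$, $b'_n=(n/C_2^2)^jb_n$ with $i,j\ll1$.
\end{lemma}
\begin{proof}
In \eqref{unf} we have $r=v_1'/v_1$, $c=v_1'v_2-v_1v_2'$ and $dr\,dv=dv_1\,dv_1'\,dv_2'/v_1'$. Consider
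\[
\Theta(v',v)=V_0(c/C)\,\Omega(v_1/C_2)\,\Omega(v_1'/(tC_1))\,\Omega(tv_2'/C_1).
\]
This is a weight in the variables $v_1'/(tC_1)$, $tv_2'/C_1$ and $v/C_2$. It vanishes for $c\le0$, and in particular for $v'=v$. For fixed $c$, the integral $\iint\Theta\,dr\,dv$ is a positive constant times $V_0(c/C)C_1C_2/t$.

On the support of $\Theta$, the functions $C_1^2/(cr)$ and $C_2^2r/c$ are bounded, with bounded derivatives in the same variables. Write
\[
1=e\Big(-\frac m{cr}-\frac{nr}c\Big)e\Big(\frac m{cr}+\frac{nr}c\Big)
\]
and expand the second factor in a Taylor series. Boundedly many terms leave a negligible error. In each term separate $v'$ from $v$ and apply \eqref{unf}. Finally, $R_t$ fixes $u$ and replaces $v'$ by $(v_1'/t,tv_2')$.
\end{proof}

\begin{lemma}\label{kl}
Let $\ba,\bb$ be supported on negative integers of size $O(H)$, and let $C\ge Hx^{2\epsilon}$ for some $\epsilon>0$. Then
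\[
\cK_q(\ba,\bb)\lea(C/H)^{1/4}(1+H/q)\|\ba\|\|\bb\|.
\]
\end{lemma}
\begin{proof}
We may take $\epsilon$ arbitrarily small. Apply Lemma~\ref{sep} with $C_1=C_2=x^\epsilon\sqrt H$. The bottom rows of the matrices $\gamma g$ are primitive vectors of a lattice of covolume $4q$, so $O(1+C_1^2/q)$ of them have length $O(C_1)$. By Cauchy's inequality and unfolding,
\[
\|\cP_q(\ba',\Psi'_{C_1})\|^2\lea(1+C_1^2/q)C_1^2\|\ba\|^2 .
\]
The derivative along the rotation group satisfies the same bound, since it rotates $v$ and changes $u$ at the rate $v_1^{-2}$. Hence the sum of the norms of the rotation eigencomponents is bounded by the square root of the right side. The same is true for $\bb'$.

Holomorphic forms and their right translates have no negative frequencies in $u$. So, by unfolding, both series are orthogonal to them. Lemma~\ref{gap} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{two}]
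Assume that $B_1\le B_2$. Put $l=ab_1$ and $N=AB_1/x$, so that $N^2\ll A$. Inside $V_2$ replace $b_2=(n^2+k)/l$ by $n^2/l$, with an error $\lea Hx^{1-\varepsilon}$. After separating the variables $a/A$, $l/(Nx)$ and $Nn/l$, we must estimate
\[
\sum_a\alpha_a\sum_{a\mid l}V_3\Big(\frac l{Nx}\Big)\sum_kw_k\sum_{n:\ l\mid n^2+k}U\Big(\frac{Nn}l\Big),
\]
where $V_3$ and $U$ are weights. By Poisson summation the innermost sum is
\[
\frac1N\sum_h\widehat U(h/N)T_h(-4k;l).
\]
The term $h=0$ contributes $\lea Hx/P$ by Lemma~\ref{mt}.

To the other terms apply Lemma~\ref{koh}. For given $d\lea N$, replace $h,l$ by $dh,dl$. Then $N$ becomes $N/d$, and the condition on $l$ becomes $q\mid l$, where $q=a/(a,d)$ or $q=[2,a/(a,d)]$. Each $q$ arises $\lea1$ times, and $(N/d)^2\ll q$. The resulting sums $\cK_q$ carry a factor $O(N^{-1}\sqrt{Nx/d})$. It therefore suffices to prove that
\begin{equation}\label{need}
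\sum_{q\asymp A}|\cK_q(\ba,\bb)|\lea H\sqrt{Nx}\,P^{-1/4}
\end{equation}
whenever $1\lea N\ll\sqrt A$, $A\ll x^{4/5}$ and $C=Nx$, for the sequences
\[
a_m=\sum_{h\ne0,\ h^2=m}\widehat U(h/N),\qquad b_{-4k}=\overline{w_k}.
\]

We use Lemma~\ref{sep} with $t=1$ and
\[
Z=P(1+A/H)^{3/2},\qquad C_2=Z\sqrt H,\qquad C_1=Nx/C_2 .
\]
It applies because $Z\ge P$ and $C_1\ge NP$. The sequence $\ba'$ has the same shape as $\ba$, with a derivative of $U$ in place of $U$, and $\bb'\ll|\bb|$. So we drop the dashes on the sequences. We claim that
\begin{align}
\sum_{q\asymp A}\|\cP_q(\ba,\Psi'_{C_1})\|^2&\lea C_1^2N(A+C_1),\label{n1}\\
\sum_{q\asymp A}\|\cP_q(\bb,\Psi_{C_2})\|^2&\lea C_2^2H\big(A+Z^{1/2}H(1+Z^2/A)\big).\label{n2}
\end{align}
We expand both norms by \eqref{unf}. The diagonal terms give the summands $A$. In the other terms $r\asymp1$ and $0<c\ll C_i^2$, and $v$ ranges over a set of measure $O(C_i^2)$.

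\emph{Proof of \eqref{n1}.} Fix $r$ and write $c=4l$, so that $l\gg A\gg N^2$. Define $U_l$ by
\[
\widehat U_l(t)=\widehat U(t)e(-N^2t^2/(4lr)).
\]
All Schwartz seminorms of $U_l$ are $\lea1$. It is enough to show that
\begin{equation}\label{sal}
\sum_{A\ll l\ll C_1^2}\frac{\tau(l)}{\sqrt l}\sum_{0<|h'|\lea N}\Big|\sum_{h\ne0}\widehat U_l(h/N)K^+(h^2,h'^2;l)\Big|\lea N(A+C_1).
\end{equation}
By Lemma~\ref{koh} and Poisson summation, the sum over $h$ is
\[
\lea\sum_{\substack{d\mid l\\d\lea N}}\Big(\frac Nd\sum_{\substack{b\in\Z\\b^2\equiv h'^2\bmod 4l/d}}\Big|U_l\Big(\frac{Nb}{2l}\Big)\Big|+\rho_{4l/d}(-h'^2)\Big),
\]
where the last term compensates for the omission of $h=0$. That term is $\lea(l,h')$, and contributes $\lea NC_1$ to \eqref{sal}.

Consider $b\ne\pm h'$ and $l\asymp L$. Only $|b|\lea L/N$ matter, and $b,h',d$ leave $\lea1$ choices of $l$. These terms contribute $\lea N\sqrt L\ll NC_1$.

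Finally let $b=\pm h'$. If $l>N^2x^\epsilon$, then $Nh'/(2l)=o(1)$. By Taylor expansion, $U_l$ is then a combination of derivatives of $U$ up to a negligible error, and these vanish near $0$. The remaining $l\lea N^2$ contribute $\lea N^3\ll NA$. This proves \eqref{sal}.

\emph{Proof of \eqref{n2}.} Insert the majorant $\Omega(q/A)$ and write $c=4qq'$, so that $q'\ll C_2^2/A$. For any $\bb_1,\bb_2$ bounded by $|\bb|$, Cauchy's inequality and orthogonality give
\[
\sum_{m,n}b_{1,m}\bar b_{2,n}K(m,n;c)\ll(c+H)H .
\]
So the terms with $q'A\le Hx^{2\epsilon}$ contribute $\lea C_2^2H^2$, as $\epsilon$ is arbitrary.

For each larger $q'$, view the sum over $q$ as a sum over $c\equiv0\bmod4q'$. The integral in \eqref{unf}, multiplied by $\Omega(c/(4q'A))C_2^{-2}$, may be treated as a weight in $c/(q'A)$, $|m|/H$ and $|n|/H$. Separate variables and apply Lemma~\ref{kl} at level $q'$. Since $q'A/H\ll Z^2$, we obtain $\lea C_2^2Z^{1/2}(1+H/q')H$. Summing over $q'\ll HZ^2/A$ proves \eqref{n2}.

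\emph{Conclusion.} We have $C_1\ll x\sqrt{A/H}/Z$. By Cauchy's inequality, the square of the left side of \eqref{need} is
\[
\lea NH\Big(A+\frac{x\sqrt{A/H}}Z\Big)\Big(A+Z^{1/2}H\Big(1+\frac{Z^2}A\Big)\Big).
\]
If $A\ge H$, then $Z^2\ll A$, and the product of the two brackets is
\[
\ll\Big(A+\frac{Hx}{AP}\Big)AP^{1/2}\ll HxP^{-1/2},
\]
because $A^2\ll x^{8/5}\le Hx/P$. If $A<H$, the product is
\[
\ll\Big(A+\frac{x\sqrt{A/H}}P\Big)HP^{1/2}\Big(1+\frac{P^2}A\Big)\ll HxP^{-1/2}.
\]
This proves \eqref{need}.
\end{proof}

\section{Proof and Discussion of the Theorems}

We need a combinatorial lemma of a familiar kind; compare Section 3 of \cite{Poly}.

\begin{lemma}\label{comb}
Let $\delta\ge0$ and $t_1,\dots,t_r>1/10$ have sum $1$, and let $\kappa>0$. Suppose that neither of the following holds.
\begin{enumerate}
\item[(a)] Some subsum $t$ of the $t_i$, possibly empty, has $t\le3/10$ and $t+\delta\ge1/5$.
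\item[(b)] One or two of the $t_i$ have sum at least $3/5$.
\end{enumerate}
Then two of the $t_i$, say $m_1\ge m_2$, lie in $(3/20,1/5)$, and one of the following holds.
\begin{enumerate}
\item[(c)] Some subsum of $\delta,t_1,\dots,t_r$ lies in $[9/20,1/2-\kappa]$.
\item[(d)] $\delta\le2\kappa$ and $m_1-m_2\le2\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
As (a) fails, $\delta<1/5$, and each $t_i$ is either \emph{large}, with $t_i>3/10$, or \emph{medium}, with $t_i+\delta<1/5$. Two medium terms have sum above $1/5$, hence above $3/10$. So three of them have sum above $9/20$.

As (b) fails, at most one term is large. If none is, there are at least six medium terms. If one is, there is also a medium term, and these two leave more than $2/5$. This requires three further medium terms.

In both cases the $t_i$ consist of four medium terms $m_1\ge\dots\ge m_4$ and others with sum $T>3/10$. Since $m_2+m_3>3/10$, we have $m_2>3/20$. The sums $T+m_2$, $T+m_1$ and $T+m_1+\delta$ exceed $9/20$, and so do their complements. If (c) fails, all three lie within $\kappa$ of $1/2$, which gives (d).
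\end{proof}

\begin{proof}[Proof of \eqref{minor}]
The powers of primes $p\le z$ contribute $\lea Hz$. It remains to treat the $\LL^{O(1)}$ boxes in \eqref{linnik} that are not bad. We replace $\log m$ by $2\log n$, with an error $\lea Hx^{1-\varepsilon}$, and absorb this factor into $W$.

Write $\varrho(d_i)=\sum_{e_ib_i=d_i}\mu(e_i)$, where $e_i$ is composed of primes $\le z$. Localize $e_i\asymp E_i$ and $b_i\asymp B_i$ smoothly, and separate them in $u(e_ib_i/D_i)$ by Mellin inversion. Each $b_i$ then carries only a weight. Put $X=\prod E_iB_i\asymp x^2$ and $X^\kappa=R^2$. Let the $t_i$ be those exponents $\log B_i/\log X$ that exceed $1/10$, and let $\delta=1-\sum t_i$. We apply Lemma~\ref{comb}.

In case (a), start from the product of the $b_i$ in the subsum. Multiply by the small $b_i$ and by the $e_i$, one at a time, until the size reaches $X^{1/5}$. If the last factor is an $e_i$, use only as many of its prime factors as are needed, in increasing order. This writes $e_i=e'e''$, with every prime factor of $e'$ smaller than every prime factor of $e''$. That condition is separated by a Fourier integral at the cost of a logarithm. The last factor used is $O(x^{1/5})$, so we obtain bilinear sums with $x^{2/5}\ll A\ll x^{3/5}$. Proposition~\ref{short} applies.

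In case (b), Proposition~\ref{two} applies, after adjoining a variable equal to $1$ if necessary.

Suppose that (a) and (b) fail. One of $m_1$ and $m_1+m_2$ lies in $[1/6,1/3]$. If $H\ge x^{2/3+\varepsilon}$, Proposition~\ref{short} therefore applies. Otherwise $H\le x$. In case (c), Proposition~\ref{long} then gives the required saving, once the exponent of $R$ is large enough. In case (d), we have $\prod E_i\le R^4$, and two of the $D_i$ lie between $x^{3/10-o(1)}$ and $x^{2/5+o(1)}$ with ratio $O(R^8)$. The box would then be bad, so this case does not occur.
\end{proof}

Thus \eqref{goal} holds. We now estimate the bad boxes. Put $\kappa_0=\log\LL/\LL$ if $H<x^{2/3+\varepsilon}$, and $\kappa_0=0$ otherwise. We have
\[
\Lambda_1(m)\ll\LL\,\varrho(m)\,\#\{(d_1,d_2)\in\mathcal D:d_1d_2\mid m\},
\]
where $\mathcal D$ consists of the pairs with $\varrho(d_1)=\varrho(d_2)=1$, $d_i\ll x^{0.41}$ and $1\le d_2/d_1\ll R^9$. The sieve bound $\sum_{d\le T}\varrho(d)\ll T/\LL$ gives $\sum_{\mathcal D}1/(d_1d_2)\ll\kappa_0$. With the prime number theorem it also gives
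\[
\sigma(0)=x\widehat W(0)+O(\kappa_0x+x\LL^{-B}).
\]

If no prime $p>z$ has $p^2\mid k$, then $\rho_{d_1d_2}(k)\ll1$. Applying an upper bound sieve with the primes $p\le Q$ to $n$ in each class modulo $d_1d_2$, we find that
\[
\psi_{\Lambda_1}(k)\ll\kappa_0x\LL\prod_{p\le Q}\Big(1-\frac{\rho_p(k)}p\Big)\ll\kappa_0x\prod_{2<p\le Q}\Big(1-\frac{\leg{-k}p}{p-1}\Big).
\]
By Lemma~\ref{tail}, the last product is $O(\SG(k))$ for all but $O(H/P)$ values of $k\asymp H$. For the excluded $k$ we use $\psi_{\Lambda_1}(k)\ll x\LL$. Hence, if $V=1$ on $[1,2]$, we have for $H\le k\le2H$
\[
\psi_\Lambda(k)-\SG(k)x\widehat W(0)\ll\kappa_0\SG(k)x+\Delta(k),\qquad\sum_k\Delta(k)^2\ll Hx^2\LL^{-B}.
\]

We apply this with $\varepsilon/2$ in place of $\varepsilon$ and with a larger $B$. Cover $y\LL^{-B-2}<k\le y$ by dyadic intervals. Approximate the indicator function of $n\le x$ by $O(\log\LL)$ functions $W_i(2^in/x)$, so that the two agree except on intervals of total length $O(x\LL^{-B-1})$. The omitted $k$ and $n$ are estimated trivially, using Lemma~\ref{tail} for $\SG(k)$. We obtain, for all $k\le y$,
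\[
E(x,k)\ll\frac{\log\LL}{\LL}\SG(k)x+\Delta(k),\qquad\sum_{k\le y}\Delta(k)^2\ll yx^2\LL^{-B},
\]
where the first term is absent if $y\ge x^{2/3+\varepsilon}$. This proves Theorem~\ref{thm2} and, by Lemma~\ref{tail}, the first part of Theorem~\ref{thm1}. For the second part, note that $\Delta(k)\le x\LL^{-2}\ll\SG(k)x/\LL$ with $O(y\LL^{4-B})$ exceptions, and that $B$ is arbitrary. \qed \newline

We close with what is not proved here. One expects Theorem~\ref{thm2} to hold for all $y\ge x^\varepsilon$. Even the first moment $\sum_{k\le y}E(x,k)$, which counts primes with $\{\sqrt p\}$ small, is to our knowledge known to be $o(xy)$ only for $y\ge x^{1/2+\varepsilon}$, by work of Balog \cite{Bal} and Harman \cite{Har}. That exponent is thus the natural target, and it is also where the range in Proposition~\ref{short} becomes empty. We do not reach it. Below $y=x^{3/5}$, none of our estimates applies to products of five factors of size $x^{2/5}$. Between $x^{3/5}$ and $x^{2/3}$, products such as six factors of size $x^{1/3}$ have to be bounded by a sieve, and this is the reason for the weaker error term in Theorem~\ref{thm1}.

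\end{document}
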